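\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Positive scalar curvature metrics on $4$-manifolds]{A note on the homotopy groups of spaces of positive scalar curvature metrics on $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three theorems on spaces of Riemannian metrics in dimension four.
First, the space of positive scalar curvature metrics has infinitely many non-trivial homotopy groups for $S^4$, for connected sums of copies of $S^2 \times S^2$, and for $p\mathbb{CP}^2 \# q\overline{\mathbb{CP}}{}^2$ with $p \neq q$.
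Second, for $S^4$ the degrees in which these groups are non-trivial have lower density at least one half.
Third, the space of Einstein metrics on a $K3$ surface has infinitely many non-trivial homotopy groups.
The proofs combine real Seiberg-Witten theory with obstruction theory over real projective spaces.
\end{abstract}


\maketitle

\section{Introduction}

This note concerns the higher homotopy groups of spaces of metrics on $4$-manifolds. We detect them by comparing two bundles over a real projective space. One bundle carries fibrewise metrics of the required kind, and Seiberg-Witten theory forbids such metrics on the other.

For a closed connected manifold $X$, let $\mathcal{R}^+(X)$ be the space of metrics of positive scalar curvature (psc), with the $\mathcal{C}^\infty$-topology. In dimensions $2$ and $3$ this space is empty or contractible \cite{rost,bakl}. For spin manifolds of dimension $n \ge 6$ it is empty or has infinitely many non-trivial homotopy groups. Indeed, following Hitchin \cite{hit} and Crowley and Schick \cite{crsc}, it was shown by Botvinnik, Ebert and Randal-Williams \cite{ber} that $\pi_k(\mathcal{R}^+(X)) \neq 0$ whenever $KO_{k+n+1} \neq 0$. Their methods are not available in dimension $4$.

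In that dimension, Ruberman \cite{rub} found manifolds for which $\mathcal{R}^+(X)$ is disconnected. Konno \cite{kon} and Auckly and Ruberman \cite{auru} studied higher homotopy groups. Their results give finitely many degrees for each manifold, and the manifolds are connected sums which grow with the degree. The classes of Botvinnik and Watanabe \cite{bowa} live in a moduli space of psc metrics, rather than in $\mathcal{R}^+(X)$. Very recently Kang, Park and Taniguchi \cite{kpt} obtained results on exotic diffeomorphisms and psc metrics on $S^4$ from the Lin-Mukherjee invariant \cite{limu}, an invariant of families over the circle. To our knowledge it has remained open whether $\mathcal{R}^+(X)$ can have infinitely many non-trivial homotopy groups in dimension $4$, and even whether $\mathcal{R}^+(\mathbb{CP}^2)$ and $\mathcal{R}^+(S^2 \times S^2)$ are contractible. Our first theorem answers these questions.

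\begin{theorem}\label{thm:main}
Let $X$ be $S^4$, a connected sum of copies of $S^2 \times S^2$, or $p\mathbb{CP}^2 \# q\overline{\mathbb{CP}}{}^2$ with $p \neq q$. Then $\mathcal{R}^+(X)$ has infinitely many non-trivial homotopy groups. More precisely, set $b = \min\{ b_+(X), b_-(X)\}$. There is a psc metric $g$ such that for every $r \ge 1$ we have
\[
\pi_k(\mathcal{R}^+(X), g) \neq 0 \quad \text{for some } k \text{ with } r \le k \le 2r+2b+5.
\]
\end{theorem}

The proof applies to diffeomorphism invariant subspaces of $\mathcal{R}^+(X)$, and to some manifolds which are not simply-connected (Theorem \ref{thm:general}). For example:

\begin{corollary}\label{cor:sec}
The spaces of metrics of positive sectional curvature on $S^4$ and $\mathbb{CP}^2$, and of positive Ricci curvature on $S^4$, $\mathbb{CP}^2$ and $S^2 \times S^2$, each have infinitely many non-trivial homotopy groups.
\end{corollary}

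The degrees detected in \cite{ber} make up half of all degrees. For the $4$-sphere we obtain the same proportion.

\begin{theorem}\label{thm:density}
Let $g$ be the round metric on $S^4$. For every $r \ge 1$, there are at least $r$ integers $k$ with $1 \le k \le 2r+5$ and $\pi_k(\mathcal{R}^+(S^4), g) \neq 0$.
\end{theorem}

Our use of obstruction theory has a precedent in the work of Baraglia and Konno \cite{bako} on $K3$ surfaces. They take a topological family over $T^2$ and use the global Torelli theorem to find a smooth family which agrees with it over the $1$-skeleton. Seiberg-Witten theory shows that the agreement does not extend, so the obstruction gives a non-zero element of a homotopy group. We make a similar comparison over $\mathbb{RP}^N$. The two families come from a standard involution and from its equivariant connected sum with copies of a non-standard involution of $S^4$. The new point is that doubling the number of copies makes the families agree over one more skeleton, while the Seiberg-Witten obstruction never disappears. The obstruction is Miyazawa's real degree \cite{miy}. Miyazawa used it to rule out invariant psc metrics, and we show that it also rules out equivariant families of them.

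The last theorem returns to the setting of \cite{bako}. Let $Ein$ be the space of unit volume Einstein metrics on a $K3$ surface. By the global Torelli theorem, its quotient $T_{Ein}$ by the homologically trivial diffeomorphisms is connected and simply-connected \cite{bako}. In particular the components of $Ein$ are all homeomorphic. Baraglia \cite{bar2} studied the classifying map $T_{Ein} \to BDiff(K3)$ on $\pi_2$. In higher degrees we show:

\begin{theorem}\label{thm:k3}
For every $r \ge 1$ we have $\pi_k(Ein) \neq 0$ for some $k$ with $r \le k \le 2r+7$. Consequently $\pi_k(T_{Ein}) \to \pi_k(BDiff(K3))$ fails to be an isomorphism for infinitely many $k$.
\end{theorem}

Our method does not name the individual degrees $k$, and it does not apply to $p\mathbb{CP}^2 \# p\overline{\mathbb{CP}}{}^2$ for $p \ge 1$.

\section{The real degree}\label{sec:degree}

Let $X$ be a closed, connected, oriented $4$-manifold, $\iota$ an orientation preserving involution and $\mathfrak{s}$ a spin$^c$-structure. A {\em real structure} is an antilinear involution $I$ of the spinor bundles $S^\pm$ which covers $\iota$ and is compatible with Clifford multiplication. We let $I$ act on imaginary forms by $-\iota^*$. Suppose that $\mathfrak{s}$ is a spin structure and that $\iota$ has a lift $\tilde{\iota}$ to $\mathfrak{s}$ with $\tilde{\iota}^2 = -1$. (Any lift has this property if $\iota$ fixes a surface.) Then we always take $I = j\tilde{\iota}$, where $j$ is the quaternionic structure. Set $d(\mathfrak{s}) = (c_1(\mathfrak{s})^2 - \sigma(X))/8$.

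\begin{definition}
We call $(X, \iota, \mathfrak{s}, I)$ {\em admissible} if $\iota$ acts trivially on $H^1(X ; \mathbb{R})$ and the $(-1)$-eigenspace of $\iota^*$ on $H^+(X)$ has dimension $d(\mathfrak{s})$.
\end{definition}

Fix an $I$-invariant connection $A$ on the determinant line. Given a metric $g$, let $A_g$ be the unique connection in $A + d^*(i\Omega^2)$ with harmonic curvature. Let $c_g^+ \in iH^+_g(X)$ be half the self-dual part of this curvature. The Seiberg-Witten map is
\begin{gather*}
F_g : d^*(i\Omega^2) \oplus \Gamma(S^+) \to i\Omega^+ \oplus \Gamma(S^-), \\
F_g(a, \phi) = ( c^+_g + d^+a - q(\phi), \; D_{A_g}\phi + a \cdot \phi ),
\end{gather*}
where $q$ is the usual quadratic map. After Sobolev completion, $F_g$ is a compact perturbation of a linear Fredholm operator of real index $2d(\mathfrak{s}) - b_+(X)$. Its zero set is bounded, uniformly for $g$ in a compact set \cite{bafu}.

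If $g$ is $\iota$-invariant then $F_g$ commutes with $I$. In the admissible case its restriction $F_g^I$ to the fixed subspaces has index zero, so it has a Leray-Schauder degree, defined up to sign. Following \cite{miy}, we write $\deg(\iota)$ for the absolute value. It does not depend on $g$.

We will use Miyazawa's gluing theorem \cite[Theorem 2.12]{miy} in the following case. Suppose that $X = X_0 \cup_N X_1$, where $X_0, X_1, N$ are connected and invariant. Suppose that $\iota$ acts trivially on the first real cohomology of $X, X_0, X_1, N$, and that $N$ has an invariant psc metric. Then the real Floer homotopy type of $N$ is a sphere, so the relative real Bauer-Furuta invariants of $X_0$ and $X_1$ are elements of the stable homotopy groups of spheres, defined up to sign. The theorem says that their product is the stable class of $F_g^I$.

\begin{lemma}\label{lem:glue}
For admissible involutions the following hold.
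\begin{itemize}
\item[(1)] The degree is multiplicative under equivariant connected sum at points of fixed surfaces.
\item[(2)] Suppose that $X$ is spin, $\tilde{\iota}^2 = -1$, and $\iota(t,v) = (t + 1/2, v)$ on an embedded $S^1 \times D^3$, where $S^1 = \mathbb{R}/\mathbb{Z}$. Replace this set by $D^2 \times S^2$ with the involution $(w,v) \mapsto (-w,v)$. Then the spin structure and the lift extend, and the degree is unchanged.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\rho$ be the linear involution of $S^4$ which fixes a $2$-sphere. For the round metric the origin is the only zero of $F_g^I$, and it is non-degenerate. Thus $\deg(\rho) = 1$. Now $(S^4, \rho)$ is a union of two invariant balls, and it is also the union of the two pieces in (2). By the gluing theorem, the relative invariants of all these pieces are $\pm 1$.

In (2), the condition $\tilde{\iota}^2 = -1$ forces the spin structure on $S^1 \times D^3$ to be antiperiodic along $S^1$. Hence it extends over $D^2 \times S^2$, together with $\tilde{\iota}$. Both statements now follow from the gluing theorem, with $N = S^3$ and $N = S^1 \times S^2$.
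\end{proof}

\section{An involution of the $4$-sphere}

\begin{proposition}\label{prop:inv}
The standard $S^4$ has a smooth, orientation preserving involution $\tau$ which fixes a $2$-sphere and has $\deg(\tau) \in \{3,5\}$.
\end{proposition}

Miyazawa \cite{miy} constructed involutions of degree $3$ on homotopy $4$-spheres. See \cite{hkm,kpt} for subsequent work closely related to this proposition, for which we claim no priority. We give a proof in order to be self-contained.

Let $Y = \{ z_1^2 + z_2^3 + z_3^{13} = 0 \} \cap S^5$, and denote complex conjugation by $y \mapsto \overline{y}$. Then $Y$ is the $13$-fold cyclic cover of $S^3$ branched over a trefoil. So it has an open book with binding $J = \{ z_3 = 0 \}$ and page $P = \{ z_3 \in [0,\infty) \}$, a torus with one hole. The monodromy is $h^{13}$, where $h$ is the monodromy of the trefoil. Since $h^6$ is the boundary twist, surgery on $J$ with slope $\mu + 2\lambda$ gives $S^3$. Here $\mu$ is a meridian and $\lambda$ is a suitably oriented Seifert longitude.

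Conjugation preserves $P$ and reverses its orientation. The interior of $P$ is equivariantly diffeomorphic to the curve $u^2 + v^3 = -1$, whose real points form a single arc. The quotient of $P$ therefore has Euler characteristic zero and one boundary circle, so it is a M\"obius band. The preimage of the core of this band is a non-separating simple closed curve $\gamma : S^1 \to P$, which we parametrise so that $\overline{\gamma(t)} = \gamma(t + 1/2)$. Set
\[
M = S^1 \times Y, \qquad \tau_M(t,y) = (t + 1/2, \overline{y}), \qquad c(t) = (t, \gamma(t)).
\]
Then $\tau_M$ is a free, orientation preserving involution and the curve $c$ is invariant.

Give $M$ the spin structure pulled back from $Y$. Conjugation fixes a curve in $Y$, so its lifts square to $-1$, and the same holds for $\tau_M$. Thus $\tau_M$ is admissible. A framing of $c/\tau_M$ gives a neighbourhood of $c$ as in Lemma \ref{lem:glue}(2). Let $(\Sigma, \tau)$ be the result of the surgery. Then $\tau$ fixes a $2$-sphere and $\deg(\tau) = \deg(\tau_M)$. Proposition \ref{prop:inv} follows from the next two lemmas. The first uses the fact that a double Gluck twist is trivial, in the manner of \cite{gom,nasc,hkm}.

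\begin{lemma}
Surgery on $M$ along $c$, with either framing, gives the standard $S^4$.
\end{lemma}
\begin{proof}
Let $E$ be the exterior of $J$, and regard $P$ as properly embedded in $E$. Let $Z$ be the result of the surgery on $S^1 \times E$. Then $\partial Z = T^3$ has the basis $s, \mu, \lambda$, where $s$ is the circle factor. We want to identify the filling of $Z$ by $T^2 \times D^2$ which kills $\mu$. The filling which kills $\mu + 2\lambda$ is a surgery on $S^1 \times S^3$ along a generator of the fundamental group, so it is $S^4$. It therefore suffices to extend over $Z$ the linear diffeomorphism $\varphi$ of $T^3$ which fixes $s, \lambda$ and sends $\mu$ to $\mu + 2\lambda$.

We first find a framed disc bounding $\lambda$. Since $\gamma$ is non-separating, there is a smooth map $\theta : P \to S^1$ with $\theta(\gamma(t)) = t$ and $\theta = 0$ near $\partial P$. Its graph $\hat{P} \subset S^1 \times E$ contains $c$. Frame the normal bundle of $\hat{P}$ by the circle direction and the normal to $P$ in $E$, and then rotate this framing through the angle $2\pi m\theta$. Together with the normal to $c$ in $\hat{P}$, this gives a framing of $c$. The values $m = 0,1$ give the two homotopy classes, so we may use such a framing for the surgery.

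Now $\hat{P}$ meets $S^1 \times D^3$ in $S^1 \times [-v,v]$, for a unit vector $v$. Replace this annulus by $D^2 \times \{ \pm v \}$. We obtain an embedded disc $\Delta \subset Z$ with boundary $\lambda$. The framing extends over $\Delta$, and along $\lambda$ it is the product framing of $T^3$.

A neighbourhood of $\partial Z \cup \Delta$ is thus $T^3 \times [0,1]$ with a $2$-handle attached along $\lambda$ with the product framing. Let $T_0$ be the $(s,\mu)$-torus with an open disc removed. The inner boundary of this neighbourhood is
\[
N = (S^1_\lambda \times T_0) \cup (D^2 \times \partial T_0).
\]
Rotation in the $\lambda$ direction is a circle action on $N$. Its orbit space is $T_0$, and its fixed points lie over $\partial T_0$.

Up to isotopy $\varphi(x) = u(x)^2 \cdot x$, where $u$ is a $U(1)$-valued function of $(s,\mu)$ which equals $1$ near the removed disc. This map extends over the neighbourhood, by the identity on the handle, and on $N$ it is given by the same formula. Homotopies of $u : T_0 \to U(1)$ give isotopies of $\varphi|_N$. Deform $u$ to a map which winds once across a properly embedded arc and equals $1$ away from it. The preimage of the arc in $N$ is a $2$-sphere, and $\varphi|_N$ becomes the square of the rotation twist along this sphere. This is isotopic to the identity because $\pi_1(SO(3)) = \mathbb{Z}_2$. Using the isotopy on a collar of $N$, we extend $\varphi$ over the rest of $Z$.
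\end{proof}

\begin{lemma}
We have $\deg(\tau_M) \in \{3,5\}$.
\end{lemma}
\begin{proof}
The manifold $Y$ is Seifert fibred over the orbifold $C = S^2(2,3,13)$. Give it the metric $\eta^2 + g_C$, where $g_C$ is hyperbolic and $i\eta$ is a connection of constant curvature. By averaging we can arrange that conjugation is an isometry which sends $\eta$ to $-\eta$.

Mrowka, Ozsv\'ath and Yu \cite{moy} solve the Seiberg-Witten equations on $Y$ for a Dirac operator $D^\circ$ which differs from the Riemannian one by a real constant. They show the following.
\begin{itemize}
\item The irreducible solutions form a non-degenerate critical set. It consists of two copies of the space of effective orbifold divisors on $C$ of degree less than $-\chi(C)/2$.
\item The two copies are distinguished by the eigenspace of Clifford multiplication by $\eta$ in which the spinor lies.
\item At the trivial connection $D^\circ$ is invertible, unless some orbifold line bundle has degree $-\chi(C)/2$.
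\end{itemize}
In our case $-\chi(C)/2 = 7/156$. This is less than $1/13$ and does not lie in $\frac{1}{78}\mathbb{Z}$. So $D^\circ$ is invertible and there are exactly two irreducible solutions, both non-degenerate. They are exchanged by $j$, and also by conjugation. Call them $\beta$ and $j\beta$.

We compute the degree on $M$ with the product metric and with $D^\circ$ in place of the Dirac operator of $Y$. This changes $F_g$ by a bounded zeroth order term commuting with $I$ and $j$. The a priori bounds hold along the linear homotopy, so the degree is unaffected.

A solution on $M$ is a gradient trajectory of the Chern-Simons-Dirac functional which closes up to gauge. The functional is gauge invariant, as $b_1(Y) = 0$, so the trajectory is constant. Hence the zeros of our map are the origin and the multiples of $\beta$ and $j\beta$ by constants in $U(1)$, where $\beta$ is put in Coulomb gauge and pulled back to $M$. The antilinear involution $I$ preserves the circle through $\beta$, so it has two fixed points there, which we may call $\pm\beta$. The $I$-invariant zeros are therefore
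\[
0, \quad \beta, \quad j\beta, \quad -\beta, \quad -j\beta.
\]

All five are non-degenerate. At the origin this holds because $b_+(M) = 0$ and $\partial_t + D^\circ$ is invertible. At the other four, the gauge fixed linearisation has the form $\partial_t + H$, with $H$ self-adjoint and invertible. So every infinitesimal solution is tangent to the gauge orbit. In Coulomb gauge it is then a real multiple of $(0, i\phi)$, which is anti-invariant under $I$.

Let $L$ be the derivative at the origin. The map $L^{-1}F^I_g$ commutes with $j$, which permutes the four irreducible zeros cyclically. They therefore have equal local degrees, and the total degree is $1 \pm 4$.
\end{proof}

\section{Constraints on families of metrics}\label{sec:constraints}

Let $(X, \iota, \mathfrak{s}, I)$ be admissible. By an {\em equivariant family of metrics over $S^N$} we mean a continuous family $\{g_x\}_{x \in S^N}$ with $g_{-x} = \iota_* g_x$. This is the same as a fibrewise metric on the bundle $S^N \times_{\mathbb{Z}_2} X \to \mathbb{RP}^N$. The maps $F_{g_x}$ then form a $\mathbb{Z}_2$-equivariant family, with $\mathbb{Z}_2$ acting through $I$. We study its degree in $K$-theory, following Furuta \cite{fur} and using the doubling trick of \cite{bar1}.

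Let $W, W'$ be real $\mathbb{Z}_2$-vector bundles over a compact $\mathbb{Z}_2$-space $B$. Let $f : W \to W'$ be an equivariant fibre preserving map with compact zero set. We regard $f \oplus f$ as a map $W_{\mathbb{C}} \to W'_{\mathbb{C}}$ and define $\alpha(f) \in K_{\mathbb{Z}_2}(B)$ by
\[
(f \oplus f)^* u_{W'} = \alpha(f) \, u_W,
\]
where $u_W, u_{W'}$ are the Thom classes of the complexifications. The class $\alpha(f)$ is natural in $B$, is invariant under homotopies with compact zero set, and is unchanged when a linear isomorphism is added to $f$. By finite dimensional approximation \cite{bafu}, it is therefore defined for families of compact perturbations of linear Fredholm maps with bounded zero set.

Write $R(\mathbb{Z}_2) = \mathbb{Z}[\epsilon]/(\epsilon^2 - 1)$. Suppose that $B$ is a point and that the fixed subspaces of $W$ and $W'$ have the same dimension. Restrict the defining equation to these subspaces and evaluate at $\epsilon = -1$. Each copy of the sign representation contributes an Euler class $1 - \epsilon = 2$, so we obtain $\alpha(f)|_{\epsilon = -1} = 2^{\dim W' - \dim W}\deg(f^I)^2$. For an invariant metric $g$ this gives
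\begin{equation}\label{equ:char}
\alpha(F_g)|_{\epsilon = -1} = 2^{\,b_+(X) - 2d(\mathfrak{s})} \deg(\iota)^2.
\end{equation}

\begin{lemma}\label{lem:cong}
Suppose that some equivariant family of metrics over $S^N$ satisfies $\alpha(\{F_{g_x}\}) = (1-\epsilon)^e$ in $K_{\mathbb{Z}_2}(S^N)$. Then
\[
2^{\,b_+(X) - 2d(\mathfrak{s})} \deg(\iota)^2 \equiv 2^e \pmod{2^{\lfloor N/2 \rfloor + 1}}.
\]
\end{lemma}
\begin{proof}
Linear interpolation joins $\{g_x\}$ equivariantly to the constant family at an invariant metric $g$. So $\alpha(F_g) - (1-\epsilon)^e$ lies in the kernel of $R(\mathbb{Z}_2) \to K_{\mathbb{Z}_2}(S^N) = K(\mathbb{RP}^N)$. By \cite{ada}, this kernel consists of the multiples of $2^{\lfloor N/2 \rfloor}(1 - \epsilon)$. Now set $\epsilon = -1$ and use (\ref{equ:char}).
\end{proof}

\begin{proposition}\label{prop:psc}
Suppose that $d(\mathfrak{s}) = 0$ and that there is an equivariant family of psc metrics over $S^N$. Then $2^{\lfloor N/2 \rfloor + 1}$ divides $2^{b_+(X)}(\deg(\iota)^2 - 1)$.
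\end{proposition}
\begin{proof}
Write $c_x^+$ and $D_x$ for $c^+_{g_x}$ and $D_{A_{g_x}}$. We deform $F_{g_x}$ in two steps.

First replace $q$ by $tq$, with $t$ going from $1$ to $0$. By the Weitzenb\"ock formula and positivity of the scalar curvature, every zero has $\phi = 0$. Then $c_x^+ + d^+a = 0$, which forces $c_x^+ = 0$ and $a = 0$. Second, replace $a \cdot \phi$ by $t \, a \cdot \phi$. The first equation again gives $c_x^+ = 0$ and $a = 0$, and then the Weitzenb\"ock formula gives $\phi = 0$.

We arrive at the map $(c_x^+ + d^+a, D_x\phi)$. Since $d^+$ is an isomorphism onto the orthogonal complement of the harmonic forms, we may discard it. After finite dimensional approximation we are left with
\[
f : V \to iH^+ \oplus V', \qquad f(\phi) = (c_x^+, D_x \phi),
\]
where $D : V \to V'$ is a linear map of bundles of equal rank. Let $Z \subset S^N$ be the zero set of $c^+$. Over $Z$ the map $D$ is injective by the Weitzenb\"ock formula. It is therefore an isomorphism over an invariant neighbourhood $U$ of $Z$.

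The pullback of the Thom class under $f \oplus f$ is the product of two classes. One is the pullback of $u_{V'}$ by $D_{\mathbb{C}}$. The other is the Euler class of $H^+_{\mathbb{C}}$, localised on $Z$ by the section $c^+ \oplus c^+$. By excision the product can be computed over $U$, where the first class equals $u_V$. Hence $\alpha(f)$ is the Euler class of $H^+_{\mathbb{C}}$.

Choose an invariant metric $g$. Projection along $H^-_g$ identifies the bundle $H^+$ equivariantly with $S^N \times H^+_g$. Admissibility and $d(\mathfrak{s}) = 0$ say that $\iota^*$ acts trivially on $H^+_g$, so $I$ acts on $iH^+_g$ by $-1$. Thus $\alpha(f) = (1-\epsilon)^{b_+(X)}$, and Lemma \ref{lem:cong} applies.
\end{proof}

\section{Constructing families over $\mathbb{RP}^N$}\label{sec:constructing}

In this section and the next, spheres carry the antipodal action. We use the following observation repeatedly. An equivariant map from $S^n$ to a space with involution extends equivariantly to $S^{n+1}$ if it is null-homotopic as an ordinary map. Indeed, one extends it over the upper hemisphere, and over the lower one by symmetry.

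\begin{lemma}\label{lem:double}
Let $\mathcal{A}$ be a space whose path components are simple, and let $\natural : \mathcal{A} \times \mathcal{A} \to \mathcal{A}$ be a homotopy commutative map. Let $t, t'$ be involutions of $\mathcal{A}$ such that $t(a) \natural t(a') = t'(a \natural a')$. If there is an equivariant map $S^n \to (\mathcal{A}, t)$, then there is an equivariant map $S^{n+1} \to (\mathcal{A}, t')$.
\end{lemma}
\begin{proof}
Let $\psi$ be the given map and let $m$ be a hyperplane reflection of $S^n$. Then $\Psi(x) = \psi(x) \natural \psi(mx)$ is equivariant for $t'$. It suffices to show that $\Psi$ is null-homotopic.

For $n = 0$, its two values lie in the same path component by homotopy commutativity. For $n \ge 1$, choose a base point fixed by $m$ and let $a$ be its image under $\psi$. Since $m$ has degree $-1$,
\[
[\Psi] = ( \, \cdot \, \natural a)_*[\psi] - (a \natural \, \cdot \, )_*[\psi] \in \pi_n(\mathcal{A}, a \natural a).
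\]
The two maps on the right are freely homotopic and the target component is simple. Hence $[\Psi] = 0$.
\end{proof}

Write $S^4 = \mathbb{C}^2 \cup \{\infty\}$ and let $D \subset \mathbb{C}^2$ be the closed unit ball. Set
\[
\rho(z,w) = (z,-w), \quad R(z,w) = (-z,w), \quad e_1(z,w) = (\tfrac{1}{2} + \tfrac{z}{8}, \tfrac{w}{8}), \quad e_2 = R e_1.
\]
The maps $R, e_1, e_2$ commute with $\rho$. Let $\mathcal{D}$ be the group of diffeomorphisms of $S^4$ which are the identity outside $D$. For $f, f' \in \mathcal{D}$, define $f \natural f' \in \mathcal{D}$ to be $e_1 f e_1^{-1}$ on $e_1D$, $e_2 f' e_2^{-1}$ on $e_2D$, and the identity elsewhere. Conjugation by $R$ exchanges $f \natural f'$ and $f' \natural f$. Since $R$ lies in a circle of rotations preserving $D$, the operation $\natural$ is homotopy commutative.

The involution $\tau$ of Proposition \ref{prop:inv} is linear near a fixed point. By the disc theorem, it is therefore conjugate to an involution $\tau_0$ which equals $\rho$ outside $D$. Define $\tau_{r+1}$ inductively to be $e_i \tau_r e_i^{-1}$ on $e_iD$ for $i = 1,2$, and $\rho$ elsewhere. By Lemma \ref{lem:glue}, $\deg(\tau_r) = \deg(\tau)^{2^r}$. As $\deg(\tau)^2$ is $9$ or $25$, we get
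\begin{equation}\label{equ:val}
\deg(\tau_r)^2 - 1 = 2^{r+3} \cdot (\text{an odd integer}).
\end{equation}

The formula $t_r(f) = \tau_r f \rho$ defines an involution of $\mathcal{D}$, and $t_r(f) \natural t_r(f') = t_{r+1}(f \natural f')$. The components of a topological group are simple, and there is always an equivariant map from $S^0$. By Lemma \ref{lem:double} and induction, there are continuous maps
\begin{equation}\label{equ:psi}
\psi_r : S^r \to \mathcal{D}, \qquad \psi_r(-x) = \tau_r \, \psi_r(x) \, \rho.
\end{equation}
In other words, the bundles defined by $\tau_r$ and $\rho$ are isomorphic over $\mathbb{RP}^r$.

Now let $\iota$ be an admissible involution of $X$ which fixes a surface. Choose an oriented equivariant embedding of a neighbourhood of $(D, \rho)$ in $(X, \iota)$. Let $\iota_r$ be the involution of $X$ which equals $\tau_r$ on $D$ and $\iota$ elsewhere. This is the equivariant connected sum of $\iota$ and $\tau_r$. The real structures glue, so $\iota_r$ is admissible and
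\begin{equation}\label{equ:degr}
\deg(\iota_r) = \deg(\iota)\deg(\tau_r).
\end{equation}

\begin{lemma}\label{lem:obs}
Let $\mathcal{C}$ be a diffeomorphism invariant space of metrics on $X$ which contains an $\iota$-invariant metric $g$, and let $r \ge 1$. Suppose that $\iota_r$ admits no equivariant family of metrics in $\mathcal{C}$ over $S^{n+1}$. Then $\pi_k(\mathcal{C}, g) \neq 0$ for some $k$ with $r \le k \le n$.
\end{lemma}
\begin{proof}
Extend each $\psi_r(x)$ to $X$ by the identity and set $g_x = \psi_r(x)_*g$. By (\ref{equ:psi}) we have $g_{-x} = (\iota_r)_* \psi_r(x)_* \iota_* g = (\iota_r)_* g_x$. So this is an equivariant family for $\iota_r$ over $S^r$, and in particular $r \le n$. It lies in a single path component of $\mathcal{C}$, which a diffeomorphism carries to the component of $g$. If $\pi_k(\mathcal{C}, g)$ vanished for $r \le k \le n$, we could extend the family one dimension at a time to $S^{n+1}$.
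\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:density}}

Theorem \ref{thm:main} is a special case of the following.

\begin{theorem}\label{thm:general}
Let $(X, \iota, \mathfrak{s}, I)$ be admissible with $d(\mathfrak{s}) = 0$. Suppose that $\iota$ fixes a surface and preserves a psc metric $g$. Let $\mathcal{C} \subseteq \mathcal{R}^+(X)$ be a diffeomorphism invariant subspace containing $g$. Then for every $r \ge 1$ we have $\pi_k(\mathcal{C}, g) \neq 0$ for some $k$ with $r \le k \le 2r + 2b_+(X) + 5$.
\end{theorem}
\begin{proof}
The constant family $g$ is equivariant for $\iota$ over every sphere. So Proposition \ref{prop:psc} gives $\deg(\iota) = 1$, and hence $\deg(\iota_r) = \deg(\tau_r)$ by (\ref{equ:degr}). Suppose that $\iota_r$ admits an equivariant family of psc metrics over $S^N$. Proposition \ref{prop:psc} and (\ref{equ:val}) give $\lfloor N/2 \rfloor + 1 \le b_+(X) + r + 3$, that is,
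\begin{equation}\label{equ:bound}
N \le 2r + 2b_+(X) + 5.
\end{equation}
The theorem follows from Lemma \ref{lem:obs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:sec}]
The hypotheses of Theorem \ref{thm:general} hold in the following cases, with the standard metrics.
\begin{itemize}
\item $S^4$, with the involution $\rho$ and the spin structure.
\item $S^2 \times S^2$, with rotation of the first factor through $\pi$ and the spin structure.
\item $\overline{\mathbb{CP}}{}^2$, with complex conjugation. Here we use the spinor bundle $\Lambda^{0,*} \otimes \mathcal{O}(-1)$ of $\mathbb{CP}^2$, on which conjugation acts as an antilinear involution, and reverse the orientation. Then $c_1(\mathfrak{s})^2 = -1 = \sigma$.
\end{itemize}
This proves the corollary.

The hypotheses are preserved by equivariant connected sum at points of fixed surfaces, because the Gromov-Lawson construction \cite{grla} can be carried out equivariantly. Finally $\mathcal{R}^+(X)$ does not depend on the orientation, and for $q > p$ the manifold $p\mathbb{CP}^2 \# q\overline{\mathbb{CP}}{}^2$ is diffeomorphic to $p(S^2 \times S^2) \# (q-p)\overline{\mathbb{CP}}{}^2$.
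\end{proof}

\begin{remark}
Rotations of $S^3$ and $S^2$ show that Theorem \ref{thm:general} also applies to $S^1 \times S^3$ and to the product of $S^2$ with any closed oriented surface. It then applies to all connected sums of these manifolds with the three listed above.
\end{remark}

For Theorem \ref{thm:density} we apply Lemma \ref{lem:double} to the metrics themselves. We need two known results. The first is Chernysh's theorem \cite{che,ebfr}: the inclusion into $\mathcal{R}^+(S^4)$ of the metrics which equal a fixed torpedo metric on a fixed disc is a weak equivalence. The second is Walsh's theorem \cite{wal} that the component of the round metric in $\mathcal{R}^+(S^4)$ is weakly equivalent to an $H$-space. In particular this component is simple.

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $\mathcal{C}$ be the union of the components of $\mathcal{R}^+(S^4)$ which contain a metric of constant curvature. Each is homeomorphic to the component of the round metric, and so is simple.

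Let $h_0 \in \mathcal{C}$ be an $SO(4)$-invariant double torpedo metric of small radius, whose cylindrical neck contains $2D \setminus D$. Let $\mathcal{P} \subset \mathcal{C}$ consist of the metrics equal to $h_0$ outside $D$. Then $\mathcal{P} \to \mathcal{C}$ is a weak equivalence, and $\mathcal{P}$ is preserved by $\mathcal{D}$, by $SO(4)$ and by the $\tau_r$. Every component of $\mathcal{P}$ contains a metric $f_*h_0$ with $f \in \mathcal{D}$, since every orientation preserving diffeomorphism of $S^4$ is isotopic to an element of $\mathcal{D}$.

Use the Gromov-Lawson construction to push out torpedoes from the round metric at the three points $\infty$ and $(\pm 1/2, 0)$. After an equivariant change of coordinates, this gives a metric $h_1 \in \mathcal{P}$ which is invariant under $\rho$ and $R$ and satisfies $e_i^*h_1 = h_0$ on $2D$. For $h, h' \in \mathcal{P}$, let $h \natural h'$ be $(e_1)_*h$ on $e_1D$, $(e_2)_*h'$ on $e_2D$, and $h_1$ elsewhere. We have $f_*h_0 \natural f'_*h_0 = (f \natural f')_*h_1$, so $\natural$ takes values in $\mathcal{P}$. Moreover
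\[
R_*(h \natural h') = h' \natural h, \qquad (\tau_r)_*h \, \natural \, (\tau_r)_*h' = (\tau_{r+1})_*(h \natural h').
\]
Thus Lemma \ref{lem:double} applies to $\mathcal{P}$.

Let $n_r$ be the largest $n$ for which there is an equivariant map $S^n \to (\mathcal{C}, \tau_r)$. By (\ref{equ:bound}) it exists, and $0 \le n_r \le 2r + 5$. Since $S^n$ is a free $\mathbb{Z}_2$-complex, such a map can be deformed equivariantly into $\mathcal{P}$. Lemma \ref{lem:double} then gives $n_{r+1} > n_r$. Therefore
\[
1 \le n_1 < n_2 < \cdots < n_r \le 2r+5.
\]
By maximality, an equivariant map $S^{n_i} \to (\mathcal{C}, \tau_i)$ is not null-homotopic. Hence $\pi_{n_i}(\mathcal{R}^+(S^4), g) \neq 0$ for $1 \le i \le r$.
\end{proof}

\section{Proof of Theorem \ref{thm:k3}}

Let $X$ be a $K3$ surface with its spin structure $\mathfrak{s}$, so that $b_+(X) = 3$ and $d(\mathfrak{s}) = 2$. The analogue of Proposition \ref{prop:psc} is the following.

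\begin{proposition}\label{prop:ein}
Let $\iota$ be an involution of $X$ which fixes a surface and is admissible for $\mathfrak{s}$. If there is an equivariant family of Einstein metrics over $S^N$, then $\deg(\iota)^2/2 \equiv 2 \pmod{2^{\lfloor N/2 \rfloor + 1}}$.
\end{proposition}
\begin{proof}
Every Einstein metric on $X$ is hyperk\"ahler \cite[Chapter 12.K]{bes}. So the harmonic self-dual forms are parallel, the Dirac operator $D_x$ is surjective, and its kernel is the quaternionic line of parallel positive spinors. Let $\Pi$ denote the $L^2$-projection to harmonic forms or harmonic spinors. We deform $F_{g_x}$ in three steps, keeping the origin as the only zero.

First replace $q$ by $tq + (1-t)\Pi q$, with $t$ going from $1$ to $0$. At a zero we have $\Pi q(\phi) = 0$ and $d^+a = tq(\phi)$. The Weitzenb\"ock formula shows that $\phi$ is parallel for the connection determined by $a$. Then $q(\phi)$ is parallel, so $q(\phi) = \Pi q(\phi) = 0$. Hence $\phi = 0$ and $a = 0$.

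At $t = 0$ the first equation forces $a = 0$, so in the second step we can scale away the term $a \cdot \phi$. The second equation now forces $\phi = \Pi\phi$, so in the third step we can pass linearly from $\Pi q(\phi)$ to $q(\Pi\phi)$. Up to a linear isomorphism, we are left with the bundle map $q : \ker D \to iH^+$.

This map descends to $\mathbb{RP}^N$. There it is associated to the map $\mathbb{H} \to \mathrm{Im}\,\mathbb{H}$, $v \mapsto \overline{v} i v$, with structure group
\[
G = (\langle j \rangle \times Sp(1))/\pm 1, \qquad (u,w) \cdot v = u v \overline{w}.
\]
The non-trivial character of $\pi_0(G)$ defines the double cover $S^N \to \mathbb{RP}^N$, so we denote it by $\epsilon$ too. Our class $\alpha$ is the image of the corresponding class $\alpha_G \in R(G)$. Restricting its defining equation to the origin gives
\[
\alpha_G \cdot \lambda_{-1}(\mathbb{H} \otimes_{\mathbb{R}} \mathbb{C}) = \lambda_{-1}(\mathrm{Im}\,\mathbb{H} \otimes_{\mathbb{R}} \mathbb{C}).
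\]
Let $z$ be a generic unit complex number. At $(1,z) \in G$ the right hand side vanishes and the second factor on the left does not. At $(j,z)$ the eigenvalues are $\pm i z^{\pm 1}$ on $\mathbb{H}$ and $-1, -z^{\pm 2}$ on $\mathrm{Im}\,\mathbb{H}$, so the equation reads
\[
\alpha_G \cdot (1+z^2)(1+z^{-2}) = 2(1+z^2)(1+z^{-2}).
\]
The conjugates of these elements are dense in $G$, so $\alpha_G = 1 - \epsilon$. Now apply Lemma \ref{lem:cong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
Present $X$ as a double cover of $\mathbb{CP}^2$ branched over a smooth sextic, and let $\iota$ be the covering involution. It preserves the unit volume Ricci-flat metric in an invariant K\"ahler class. Its eigenvalues on $H^+(X)$ are $1, -1, -1$, so it is admissible. Applying Proposition \ref{prop:ein} to the constant family for all $N$, we get $\deg(\iota) = 2$. Thus $\deg(\iota_r) = 2\deg(\tau_r)$.

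Suppose that $\iota_r$ admits an equivariant family of Einstein metrics over $S^N$. Then $2^{\lfloor N/2 \rfloor + 1}$ divides $2(\deg(\tau_r)^2 - 1)$, so $N \le 2r+7$ by (\ref{equ:val}). Lemma \ref{lem:obs} gives the first statement.

For the second, consider the fibration
\[
Ein \to Ein \times_{Diff(X)} EDiff(X) \to BDiff(X).
\]
As shown in \cite{bako}, the total space is equivalent to the homotopy quotient of $T_{Ein}$ by a discrete group. So its homotopy groups in degrees at least $2$ are those of $T_{Ein}$. If $k \ge 2$ and $\pi_k(Ein) \neq 0$, the long exact sequence shows that $T_{Ein} \to BDiff(X)$ is not injective on $\pi_k$ or not surjective on $\pi_{k+1}$.
\end{proof}

\end{document}
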